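\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\hphi}{\widehat{\phi}}
\newcommand{\tphi}{\widetilde{\phi}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\card}{Card}

\title{Robust versions of arbitrary Gaussian estimators}
\author{Claude}
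\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every estimator designed for Gaussian noise has a robust version.
This is a statistic of a sample of Poisson size that has the same expectation,
and no larger variance, under every distribution obeying a given bound on second
moments. It follows that Gaussian noise is least favourable, with constant one,
for every problem with quadratic loss. In dimension $d=o(n)$, for any constraint
set and any bounded functional of the mean, the minimax risk under a covariance
bound is the Gaussian one, up to a factor $1+\eta$ in the sample size, for any
$\eta>0$, and an exponentially small remainder.

We then treat other losses. Error probabilities of tests and $L^p$ risks are at
most doubled, and deviation bounds in Hilbert norm are kept up to constants. As
an application, density estimation and Gaussian white noise are equivalent for
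quadratic losses without any smoothness assumption.

The construction also works when the noise is a martingale difference sequence.
\end{abstract}

\noindent{\small{\bf Keywords and phrases:} heavy tails, minimax risk, least
favourable noise, comparison of experiments, density estimation.}

\section{Introduction}

This paper asks whether everything that can be learned about a mean under
Gaussian noise can still be learned when the noise only has a finite variance.
Let $X_1,\ldots,X_n$ be i.i.d.\ in $\R^d$, with mean $\theta$ and covariance at
most $\sigma^2I$. The mean lies in a known set $\Theta$, and we want to estimate
$T(\theta)$, where $T$ maps $\Theta$ into the unit ball of a Hilbert space. Call
$\Rc_n$ the minimax quadratic risk over all such distributions, and $\Gc(v)$ the
minimax risk when one observes a vector with law $\mathcal N(\theta,vI)$. We
prove that, for all $\eta\in(0,1)$,
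\begin{equation}\label{eq.main}
\Gc\Big(\frac{\sigma^2}{n}\Big)\ \leq\ \Rc_n\ \leq\
\Gc\Big(\frac{(1+\eta)\sigma^2}{n}\Big)+Ce^{d-c\eta^2n},
\end{equation}
where $C$ and $c$ are absolute constants. The set $\Theta$ need not be convex,
and $T$ need not be linear or even continuous. Feeding the empirical mean to a
Gaussian estimator does not give \eqref{eq.main}: the central limit theorem is
not uniform over distributions with a given variance, even for $d=1$.

Particular cases of this question have driven the theory of heavy-tailed
estimation since Catoni \cite{Ca} matched the Gaussian deviations for a real
mean. Lerasle and Oliveira \cite{LO} used the median of means to carry the Lasso
and a method of estimator selection, first analysed for bounded or Gaussian
data, over to unbounded settings. Gaussian rates were later obtained for a mean
vector \cite{LM}, for regression \cite{LL} and uniformly over classes of
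functions \cite{BM}. Recent papers treat $\ell_p$ norms \cite{ACHLZ},
star-shaped constraints \cite{PPN} and nonparametric regression \cite{LN}. Sharp
Gaussian constants have been studied mainly for the unconstrained mean: on the
line \cite{Ca,LV1}, in very high dimension \cite{LV2}, and when the dimension is
small compared with the logarithm of the inverse failure probability
\cite{GHP,scale}.

These results are proved one problem at a time. One first understands why a
Gaussian procedure works, then rebuilds it from robust estimators of real means,
usually at the cost of a constant or a logarithm. Our method needs no
understanding of the Gaussian problem, and \eqref{eq.main} holds even when the
order of $\Gc$ is unknown. Given a Gaussian estimator $\phi$, let $F(\theta)$ be
its expectation. We simply estimate $F(\theta)$ without bias, using a Poisson
number of observations. The main observation of the paper is that the resulting
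statistic $\hphi$ never has a larger variance than $\phi$. The comparison holds
at each $\theta$ and in any dimension, so oracle inequalities and adaptation
properties are inherited too.

The ingredients are classical. Unbiased estimation of polynomials is the usual
tool for nonsmooth functionals, both in Gaussian models \cite{LNS,CL} and under
Poisson sampling \cite{JVHW,WY}. Our variance inequality reflects the fact that
Gaussian and Poisson functionals are described by the same Fock space, on which
a contraction of the underlying space acts as a contraction; see
\cite[Chapter 4]{Ja} and \cite[Chapter 18]{LP}. Comparing two experiments through
all their quadratic risks is close to the ``less noisy'' order of information
theory \cite{MP}. To our knowledge, the statistical comparison drawn from these
facts is new.

A variance inequality may seem too weak to give exponential deviation bounds.
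However, it can be applied to the indicator of the event that $\phi$ makes an
error. The variance of this indicator is at most the probability of the error,
however small that is. In this way we transfer error probabilities of tests and
convex risks with a factor $2$, and deviation bounds in Hilbert norm up to
constants. Some restriction on the loss is necessary: we give a decision problem
that is easy under Gaussian noise and impossible under finite variance.

In density estimation the argument can be run in both directions. Nussbaum
\cite{Nu} proved that this model is asymptotically equivalent to white noise for
H\"older densities of smoothness larger than $1/2$, and the equivalence fails at
smoothness $1/2$ \cite{BZ}. We show that the two models have comparable
quadratic risks for every class of densities bounded above and below, and
asymptotically the same risks on shrinking uniform neighbourhoods.

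The results have three limitations. The bound $\sigma$ must be known, as it is
in the Gaussian benchmark, whereas \cite{LO} avoids this. We make no general
claim of computational efficiency. Finally, ``robust'' refers to heavy tails, as
in \cite{Ca,LO}, and not to adversarial outliers.

Section \ref{sec.basic} gives the construction and deduces \eqref{eq.main}.
Section \ref{sec.losses} deals with other losses, Section \ref{sec.appl} with
applications and Section \ref{sec.mart} with dependent data. Most proofs are
gathered in the appendix.

\section{Robust version of a Gaussian estimator}\label{sec.basic}

Let $\Lambda$ be a finite or countable set. For $x\in\R^\Lambda$ and finitely
supported $a\in\R^\Lambda$, write $\ps{a}{x}=\sum_\lambda a_\lambda x_\lambda$,
and let $|\cdot|$ be the $\ell_2$ norm. Let $X_1,X_2,\ldots$ be i.i.d.\ in
$\R^\Lambda$ with law $P$. We only assume that, for a known $\sigma>0$,
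\begin{equation}\label{C}\tag{$\mathbf{C}_\sigma$}
\E\ps{a}{X_1}^2\leq\sigma^2|a|^2\qquad\text{for all finitely supported }a .
\end{equation}
The mean $\theta$ of $P$ then satisfies $|\theta|\leq\sigma$. The moment in
\eqref{C} is not centred; we return to covariances in Theorem \ref{thm.minimax}.

Fix $m>0$ and let $N$ be a Poisson variable with mean $m$, independent of the
data. A \emph{statistic} is a measurable function of $(N,X_1,\ldots,X_N)$ that
does not depend on $P$. We compare statistics with estimators based on
\[
Y=\theta+\frac{\sigma}{\sqrt m}\,G ,
\]
where $G$ has independent standard Gaussian coordinates. Let $Q_\theta$ be the
law of $Y$. A measurable map $\phi$ from $\R^\Lambda$ to a separable Banach
space is called \emph{regular} if $\int\norm{\phi}^4dQ_0<\infty$. Bounded maps
are regular, and so are maps of polynomial growth when $\Lambda$ is finite.
Throughout, $H$ is a separable real Hilbert space.

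\begin{theorem}\label{thm.main}
For every regular $\phi:\R^\Lambda\to H$ there is a statistic $\hphi$ such that,
for all $P$ satisfying \eqref{C} and all $h\in H$,
\[
\E\hphi=\E\phi(Y),\qquad \var\ps{h}{\hphi}\leq\var\ps{h}{\phi(Y)} .
\]
In particular, for all $t\in H$ and all bounded operators $A$ on $H$,
\begin{equation}\label{eq.quad}
\E\norm{A(\hphi-t)}^2\leq\E\norm{A(\phi(Y)-t)}^2 .
\end{equation}
When $\Lambda$ is finite, $\hphi$ is given by
\begin{equation}\label{eq.formula}
\hphi=\Big[\prod_{i=1}^N\Big(1+\frac1m\ps{X_i}{\nabla}\Big)F\Big](0),
\qquad\text{where } F(\theta)=\int\phi\,dQ_\theta .
\end{equation}
\end{theorem}
\noindent The proof is in Section \ref{pf.main}.

\begin{remark}
For $\phi(y)=y$, formula \eqref{eq.formula} gives $m^{-1}\sum_iX_i$. For a
polynomial it gives a combination of U-statistics. In general $\hphi$ is an
average of the values of $\phi$ with \emph{signed} weights. Remark
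\ref{rem.nokernel} shows that positive weights cannot do the job.
\end{remark}

\begin{remark}\label{rem.n}
The Poisson sample size costs almost nothing. If exactly $n$ observations are
available, draw $N$ conditionally on $N\leq n$. This multiplies the bound on any
nonnegative risk by at most
\[
\kappa=1/\P(N\leq n).
\]
For $m=n$ we have $\kappa\leq2$. For $m=(1-\eta)n$ we have
$\kappa\leq(1-e^{-\eta^2n/2})^{-1}$, by \eqref{eq.poisson} below.
\end{remark}

We now come back to the introduction. Let $\Theta\subset\R^d$, let
$T:\Theta\to H$ satisfy $\norm{T}\leq1$, and set
\[
\Gc(v)=\inf_\phi\sup_{\theta\in\Theta}\E\norm{\phi(\theta+\sqrt v\,G)-T(\theta)}^2,
\qquad
\Rc_n=\inf_{\widehat T}\sup_P\E\norm{\widehat T(X_1,\ldots,X_n)-T(\theta)}^2 .
\]
The last supremum is over all laws $P$ with mean $\theta\in\Theta$ and
covariance at most $\sigma^2I$.

\begin{theorem}\label{thm.minimax}
There are absolute constants $C,c>0$ such that \eqref{eq.main} holds for all
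$d$, $n$, $\sigma$, $\Theta$, $T$ and $\eta\in(0,1)$. If $\Theta$ lies in a ball
of radius $\rho\sigma$, then, whatever the dimension,
\[
\Rc_n\leq2\,\Gc\big((1+\rho^2)\sigma^2/n\big).
\]
\end{theorem}
\noindent The proof is in Section \ref{pf.minimax}.

\begin{remark}
Since $\Theta$ and $T$ are arbitrary, a linear change of variables replaces
$\sigma^2I$ by any known positive definite matrix. The dimension enters only
through a preliminary estimator, which must locate $\theta$ within
$\sigma\sqrt\eta/2$ so that the recentred data satisfy \eqref{C} with a slightly
larger $\sigma$. Any preliminary estimator adapted to $\Theta$ may be used
instead. The same recentring applies to the bounds on probabilities in Section
\ref{sec.losses}, and adds $Ce^{d-c\eta^2n}$ to them.
\end{remark}

\begin{remark}
The remainder in \eqref{eq.main} cannot be removed. Let $\sigma=1$,
$d=n\,101^n$, $\Theta=\{0,10e_1,\ldots,10e_d\}$ and
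$T(\theta)=\un_{\theta\neq0}$. Comparing the largest coordinate with $5$ gives
$\Gc(2/n)\leq de^{-25n/4}\to0$. Now let the coordinates of $X_1$ be independent,
equal to $10$ with probability $1/101$ and to $-1/10$ otherwise. Under the $j$-th
alternative, replace coordinate $j$ by the constant $10$. For $n$ observations,
the $\chi^2$ divergence of the uniform mixture of alternatives from the null is
$(101^n-1)/d\to0$. Hence $\Rc_n\geq1/4-o(1)$.
\end{remark}

\section{Other losses}\label{sec.losses}

The results of this section follow one pattern. We encode the output of $\phi$
as a vector in a Hilbert space, apply Theorem \ref{thm.main}, and decode the
result nonlinearly. All inequalities hold simultaneously for all $P$ satisfying
\eqref{C}.

\subsection{Tests and discrete decisions}

\begin{theorem}\label{thm.discrete}
Let $\phi$ be a measurable map from $\R^\Lambda$ to a countable set
$\mathcal A$. There is a randomized statistic $\tphi$ with values in
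$\mathcal A$ such that, for all finite nonempty $S\subset\mathcal A$,
\[
\P(\tphi\notin S)\leq(1+\card S)\,\P(\phi(Y)\notin S).
\]
\end{theorem}
\noindent The proof is in Section \ref{pf.discrete}. In problems with a single
correct answer, such as testing or support recovery, the error probability is at
most doubled. Every sharp threshold for consistency in the Gaussian model is
therefore attained under \eqref{C}.

\begin{remark}
Suppose that $\phi$ takes values in a normed space of dimension $D$ and that
$\P(\norm{\phi(Y)-t}>r)\leq\delta$. Round $\phi$ to a maximal
$\epsilon r$-separated set. By a volume comparison, at most $(3+2/\epsilon)^D$
points of this set are within $(1+\epsilon)r$ of $t$. Hence
\[
\P\big(\norm{\tphi-t}>(1+\epsilon)r\big)\leq\big(1+(3+2/\epsilon)^D\big)\delta .
\]
When $D=o(\ln\delta^{-1})$, both the radius and the exponent $\ln\delta^{-1}$ are
kept up to $1+o(1)$. For the mean itself in Euclidean norm, this is known, even
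with unknown $\sigma$ \cite{scale}. Here the norm, the functional and the
constraint are arbitrary.
\end{remark}

\begin{remark}\label{rem.nokernel}
The factor $1+\card S$ cannot be replaced by a constant, even with a constant
factor more data. Let $\epsilon\in\{\pm1\}^d$ and $X_1=\sqrt d\,\epsilon_Je_J$,
with $J$ uniform on $\{1,\ldots,d\}$. Then \eqref{C} holds with $\sigma=1$, and
$\theta=\epsilon/\sqrt d$. The task is to find $a\in\{\pm1\}^d$ with
$\ps{a}{\epsilon}\geq\sqrt{md}/2$. Let $m\to\infty$ and $m/d\to0$. For
$a=\operatorname{sign}Y$, the variable $\ps{a}{\epsilon}$ has mean equivalent to
$\sqrt{2md/\pi}$ and variance at most $d$, so this rule succeeds with
probability tending to $1$. On the other hand, $O(m)$ observations reveal only
$O(m)$ signs. For uniform $\epsilon$, any rule based on them has
$\ps{a}{\epsilon}\leq O(m)+O_{\P}(\sqrt d)$, and fails with probability tending
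to $1$. In particular, no Markov kernel turns the sample into an approximate
copy of $Y$.
\end{remark}

\subsection{Convex losses}

Let $\mu$ be a $\sigma$-finite measure on a countably generated measurable
space.

\begin{theorem}\label{thm.convex}
For every regular $\phi:\R^\Lambda\to L^1(\mu)$ there is a statistic $\tphi$
such that, for all $t\in L^1(\mu)$ and all convex $\Omega:\R\to\R_+$ with
$\Omega(0)=0$,
\[
\E\int\Omega(\tphi-t)\,d\mu\leq2\,\E\int\Omega(\phi(Y)-t)\,d\mu .
\]
In particular, $\E\norm{\tphi-t}_p^p\leq2\,\E\norm{\phi(Y)-t}_p^p$ for all
$1\leq p<\infty$.
\end{theorem}
\noindent The proof is in Section \ref{pf.convex}.

\begin{remark}
The statistic does not depend on $\Omega$. Take for $\mu$ a point mass, so that
$\phi$ is real valued, and take $\Omega(z)=(e^{uz}-1)_+$. This gives
$\E e^{u(\tphi-t)}\leq1+2\,\E e^{u(\phi(Y)-t)}$ for all $u\in\R$. A sub-Gaussian
bound on the Laplace transform of $\phi(Y)-t$ thus yields deviation bounds for
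$\tphi$ with the same variance factor, at all confidence levels at once.
\end{remark}

\subsection{Deviations in Hilbert norm}

\begin{theorem}\label{thm.dev}
Let $\phi:\R^\Lambda\to H$ be measurable.
\begin{enumerate}
\item[(i)] If $\phi$ is regular and $2\leq p<\infty$, there is a statistic
$\tphi$ such that, for all $t\in H$,
\[
\E\norm{\tphi-t}^p\leq2^{p+1}\,\E\norm{\phi(Y)-t}^p .
\]
\item[(ii)] If $r>0$ and $0<\delta\leq1/1600$, there is a statistic $\tphi$ such
that, for all $t\in H$,
\[
\P(\norm{\phi(Y)-t}>r)\leq\delta^2
\quad\Longrightarrow\quad
\P(\norm{\tphi-t}>1600\,r)\leq4\delta .
\]
\end{enumerate}
\end{theorem}
\noindent The proof is in Section \ref{pf.dev}.

\begin{remark}
With $\phi(y)=y$ on $\R^d$, part (ii) gives the rate
$\sigma\sqrt{(d+\ln\delta^{-1})/m}$ of \cite{LM} under \eqref{C}. For any other
problem it says that the dependence on the confidence level is, up to constants,
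no worse than under Gaussian noise. We do not know whether (ii) holds for every
norm with constants free of the dimension.
\end{remark}

\section{Application to three statistical problems}\label{sec.appl}

In this section the sample size is $n$, and $\kappa$ is as in Remark
\ref{rem.n}. The choice $m=n-n^{2/3}$ gives $m/n\to1$ and $\kappa\to1$.

\subsection{Sparse vectors}

\begin{proposition}
Assume that each coordinate of $X_1\in\R^d$ has second moment at most
$\sigma^2$, and that $\theta$ has at most $k$ nonzero coordinates, where
$1\le k\le d$. There is an estimator such that
\[
\E|\widehat\theta-\theta|^2\leq2\kappa\,\frac{\sigma^2k}{m}\ln\frac{ed}{k}.
\]
\end{proposition}
\begin{proof}
Let $v=\sigma^2/m$. Soft thresholding of a $\mathcal N(\theta_j,v)$ variable at
level $\tau\sqrt v$ has risk at most $(1+\tau^2)v$, and at most $e^{-\tau^2/2}v$
if $\theta_j=0$; see \cite[Chapter 8]{Jo}. Take $\tau^2=2\ln(d/k)$ and apply
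Theorem \ref{thm.main} to each coordinate separately.
\end{proof}

The constant $2$ is the Gaussian minimax constant as $k/d\to0$ \cite{DJHS,Jo}.
Nothing is assumed on the correlations between coordinates. Here
\eqref{eq.formula} is a linear combination of the elementary symmetric
polynomials of the $N$ values observed in each coordinate.

\subsection{Model selection in density estimation and regression}\label{sec.ms}

Let $\nu$ be a known probability measure such that $L^2(\nu)$ has a countable
orthonormal basis $(\psi_\lambda)_{\lambda\in\Lambda}$. We consider two
frameworks.
\begin{itemize}
\item \emph{Density estimation.} We observe i.i.d.\ points $\xi_i$ with density
$s\leq\sigma^2$ with respect to $\nu$, and set
$X_i=(\psi_\lambda(\xi_i))_\lambda$.
\item \emph{Heteroscedastic regression.} We observe i.i.d.\ pairs $(\xi_i,R_i)$
with $\xi_i\sim\nu$, $\E(R_i|\xi_i)=s(\xi_i)$ and $\E(R_i^2|\xi_i)\leq\sigma^2$,
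and set $X_i=(R_i\psi_\lambda(\xi_i))_\lambda$.
\end{itemize}
In both cases \eqref{C} holds and $\theta$ is the sequence of coefficients of
$s$. The Gaussian model is then the white noise model
\begin{equation}\label{eq.wn}
Y(u)=\int us\,d\nu+\sqrt v\,W(u),\qquad u\in L^2(\nu),
\end{equation}
where $W$ is an isonormal process and $v=\sigma^2/m$. So all the theorems above
carry upper bounds from white noise to these frameworks. This covers estimation
of $s$, tests, and nonsmooth functionals such as those of \cite{LNS}. Here is
one example.

\begin{proposition}
Let $(S_j)$ be a finite collection of finite-dimensional subspaces of
$L^2(\nu)$, let $s_j$ be the projection of $s$ onto $S_j$, and let $(\pi_j)$ be
a probability vector. In both frameworks there is an estimator such that
\[
\E\norm{\widehat s-s}^2\leq\kappa\min_j\Big\{\norm{s-s_j}^2
+\frac{\sigma^2}{m}\Big(\dim S_j+4\ln\frac1{\pi_j}\Big)\Big\}.
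\]
\end{proposition}
\begin{proof}
In the Gaussian model on the span of the $S_j$, the mixture of projection
estimators of Leung and Barron \cite{LB} satisfies this inequality with
$\kappa=1$. It has linear growth, so it is regular. Apply \eqref{eq.quad} and
Remark \ref{rem.n}.
\end{proof}

No condition is put on the sup-norms or on the fourth moments of the functions
in the models.

\subsection{Equivalence of density estimation and white noise}

Let $\mathcal S$ be any set of probability densities with respect to $\nu$ such
that $0<b_-\leq s\leq b_+<\infty$ for all $s\in\mathcal S$. Let
$T:\mathcal S\to H$ satisfy $\norm{T}\leq1$. Denote by $\Dc_n$ the minimax
quadratic risk for $T(s)$ from $n$ i.i.d.\ observations with density $s$, and by
$\Gc(v)$ the same risk in the model \eqref{eq.wn}.

\begin{theorem}\label{thm.equiv}
For all $n\geq1$ and $\eta\in(0,1)$,
\[
\Gc\Big(\frac{b_-}{(1+\eta)n}\Big)-e^{-\eta^2n/4}\ \leq\ \Dc_n\ \leq\
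\Gc\Big(\frac{b_+}{(1-\eta)n}\Big)+e^{-\eta^2n/2}.
\]
\end{theorem}
\noindent The proof is in Section \ref{pf.equiv}.

\begin{remark}
Since $\nu$ is arbitrary, we may take for it the centre of a local
neighbourhood. If the densities tend to $1$ uniformly, however slowly, the two
noise levels are both $(1+o(1))/n$. No smoothness is involved, and the sample
space needs no topology. This does not contradict \cite{BZ}, because equivalence
in Le Cam's sense concerns all bounded losses.
\end{remark}

\section{Extension to martingale noise}\label{sec.mart}

Independence plays a small role in the construction. Let $(X_i)_{i\geq1}$ be
adapted to a filtration $(\Fc_i)_{i\geq0}$, and let $N$ be independent of this
filtration. Assume that, for a deterministic $\theta$, all $i$ and all finitely
supported $a$,
\begin{equation}\label{CM}\tag{$\mathbf{CM}_\sigma$}
\E(X_i|\Fc_{i-1})=\theta,\qquad
\E\big(\ps{a}{X_i}^2\big|\Fc_{i-1}\big)\leq\sigma^2|a|^2 .
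\end{equation}

\begin{theorem}\label{thm.mart}
Theorems \ref{thm.main}, \ref{thm.discrete}, \ref{thm.convex} and \ref{thm.dev}
hold under \eqref{CM}, with the same statistics and the same constants.
\end{theorem}
\noindent The proof is in Section \ref{pf.mart}. The law of each observation may
thus be chosen by an adversary who has seen the previous ones.

\appendix

\section{Proofs for quadratic losses}

\subsection{Proof of Theorem \ref{thm.main}}\label{pf.main}

For finitely supported $a$ and $j\geq0$, let
\[
w_a(y)=\exp\Big(m\ps{a}{y}-\frac{m\sigma^2}{2}|a|^2\Big),\qquad
\Pi_j(a)=\prod_{i=1}^j(1+\ps{a}{X_i}).
\]
Let $M(a,b)=\E\ps{a}{X_1}\ps{b}{X_1}$. Since $\E z^N=e^{m(z-1)}$ for all real
$z$, we have $\E\Pi_N(a)=e^{m\ps{a}{\theta}}=\E w_a(Y)$, and
\begin{align}
\E\,\Pi_N(a)\Pi_N(b)&=e^{m\ps{a+b}{\theta}}\,e^{mM(a,b)},\notag\\
\E\,w_a(Y)w_b(Y)&=e^{m\ps{a+b}{\theta}}\,e^{m\sigma^2\ps{a}{b}}.\label{eq.gauss}
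\end{align}
Let $\mathcal W$ be the space of finite sums $\phi=\sum_jh_jw_{a_j}$, with
$h_j\in H$. The functions $w_a$ are linearly independent, so
$\Gamma\phi=\sum_jh_j\Pi_N(a_j)$ defines a linear map on $\mathcal W$. It does
not depend on $P$.

By \eqref{C}, $0\leq M(a,a)\leq\sigma^2|a|^2$. We apply Lemma \ref{lem.schur}
with $c_j=\ps{h}{h_j}e^{m\ps{a_j}{\theta}}$ and get, for all $\phi\in\mathcal W$
and $h\in H$,
\begin{equation}\label{eq.onW}
\E\,\Gamma\phi=\E\phi(Y),\qquad \E\ps{h}{\Gamma\phi}^2\leq\E\ps{h}{\phi(Y)}^2 .
\end{equation}
Moreover, $\int(dQ_\theta/dQ_0)^2dQ_0=e^{m|\theta|^2/\sigma^2}\leq e^m$. By the
Cauchy--Schwarz inequality, every regular $\phi$ satisfies
\begin{equation}\label{eq.L4}
\E\norm{\phi(Y)}^2\leq e^{m/2}\norm{\phi}_{L^4(Q_0)}^2 .
\end{equation}
Summing \eqref{eq.onW} over an orthonormal basis of $H$ shows that the right
side of \eqref{eq.L4} also bounds $\E\norm{\Gamma\phi}^2$ when
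$\phi\in\mathcal W$.

The functions $w_a$ span a dense subspace of $L^4(Q_0)$. Indeed, suppose that
$f\in L^{4/3}(Q_0)$ annihilates all of them. Then every finite-dimensional
marginal of the signed measure $f\,dQ_0$ has zero Laplace transform, so $f=0$.
Given a regular $\phi$, we can therefore choose $\phi_k\in\mathcal W$ with
$\norm{\phi_k-\phi}_{L^4(Q_0)}\leq2^{-k}$. This choice does not involve $P$.

Define $\hphi=\lim_k\Gamma\phi_k$ where the limit exists, and $\hphi=0$
elsewhere. Under each $P$ satisfying \eqref{C}, the $L^2$ norms of
$\Gamma\phi_{k+1}-\Gamma\phi_k$ are summable. Hence $\Gamma\phi_k\to\hphi$
almost surely and in $L^2$. Also $\phi_k(Y)\to\phi(Y)$ in $L^2$, by
\eqref{eq.L4}. Passing to the limit in \eqref{eq.onW} proves the first claim.
Inequality \eqref{eq.quad} follows by taking $h=A^*e$ and summing over the
vectors $e$ of an orthonormal basis.

Finally, let $\Lambda$ be finite. For $\phi=w_a$ we have
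$F(\theta)=e^{m\ps{a}{\theta}}$, and the right side of \eqref{eq.formula} is
$\Pi_N(a)$. Each derivative of $F$ at $0$ is the integral of $\phi$ against a
polynomial with respect to $Q_0$, hence is continuous in $\phi\in L^4(Q_0)$. So
$\Gamma\phi_k$ converges everywhere to the right side of \eqref{eq.formula}.
\qed

\subsection{Proof of Theorem \ref{thm.minimax}}\label{pf.minimax}

The class contains the laws $\mathcal N(\theta,\sigma^2I)$, for which the
empirical mean is sufficient. This gives the lower bound. For the upper bounds
we may use randomized estimators, since averaging over the randomization does
not increase a quadratic risk. By projection, we may also assume that Gaussian
estimators take values in the unit ball of $H$. They are then regular.

Suppose that $\Theta$ lies in the ball with centre $\theta_0$ and radius
$\rho\sigma$. The vectors $X_i-\theta_0$ satisfy \eqref{C} with
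$(1+\rho^2)\sigma^2$ in place of $\sigma^2$. Theorem \ref{thm.main} and Remark
\ref{rem.n}, with $m=n$, give the second claim.

For \eqref{eq.main} we use the following consequence of the main theorem of
\cite{LM}. There is an absolute constant $c_0>0$ such that, for
$1\leq x\leq c_0n_0$, some estimator $\widetilde\theta$ based on $n_0$
observations satisfies
\[
\P\Big(|\widetilde\theta-\theta|^2>\frac{\sigma^2(d+x)}{c_0n_0}\Big)\leq2e^{-x}
\]
under every law with covariance at most $\sigma^2I$. Take
$n_0=\lceil\eta n/8\rceil$ and $x=c_0\eta n_0/4-d$. If $x<1$, then
\eqref{eq.main} follows from $\Rc_n\leq1$, provided that $C\geq e$ and
$c\leq c_0/32$. Otherwise, round $\widetilde\theta$ to a fine lattice. It then
takes countably many values, and the event
$B=\{|\widetilde\theta-\theta|^2>\eta\sigma^2/3\}$ has probability at most
$2e^{d-c_0\eta^2n/32}$.

Let $v=(1+\eta)\sigma^2/n$, $m=(1-\eta/3)n$ and $\sigma_1^2=mv$. We have
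$\sigma_1^2\geq(1+\eta/3)\sigma^2$. Condition on the first $n_0$ observations.
Outside $B$, the remaining vectors $X_i-\widetilde\theta$ satisfy \eqref{C} with
$\sigma_1$, and their mean is $\theta-\widetilde\theta$. Given a Gaussian
estimator $\phi$, apply Theorem \ref{thm.main} to these vectors and to
$\phi(\cdot+\widetilde\theta)$. Return the projection of the result onto the unit
ball if $N\leq n-n_0$, and $0$ otherwise. By \eqref{eq.quad}, the risk is at
most
\[
\E\norm{\phi(\theta+\sqrt v\,G)-T(\theta)}^2+4\P(B)+\P(N>n-n_0).
\]
The last event implies $N\geq(1-\eta/8)n$. By \eqref{eq.poisson}, its
probability is at most $e^{-\eta^2n/50}$. Taking the supremum over $P$ and the
infimum over $\phi$ gives \eqref{eq.main}. \qed

\subsection{Proof of Theorem \ref{thm.equiv}}\label{pf.equiv}

For the upper bound, apply Theorem \ref{thm.main} as in Section \ref{sec.ms},
with $\sigma^2=b_+$ and $m=(1-\eta)n$. Return $0$ when $N>n$, and use
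\eqref{eq.poisson}.

For the lower bound, let $m=(1+\eta)n$ and $v=b_-/m$. Let $\P_s$ be the law of
the Poisson process $\{\xi_1,\ldots,\xi_N\}$ with intensity $ms\,d\nu$. Take any
estimator based on $n$ observations, with values in the unit ball. Let $\chi$ be
its average over all ordered $n$-tuples of distinct indices in $\{1,\ldots,N\}$,
with $\chi=0$ if $N<n$. By Jensen's inequality and \eqref{eq.poisson}, the risk
of $\chi$ exceeds that of the estimator by at most $e^{-\eta^2n/4}$. It remains
to find an estimator $\phi$ in \eqref{eq.wn} whose risk is at most that of
$\chi$ for all $s\in\mathcal S$.

For measurable $u$ with values in $[-1,0]$, let
\[
\Pi(u)=\prod_{i=1}^N(1+u(\xi_i)),\qquad
w_u=\exp\Big(mY(u)-\frac{mb_-}{2}\int u^2d\nu\Big).
\]
Then
\begin{align*}
\E_s\,\Pi(u)\Pi(u')&=e^{m\int(u+u')s\,d\nu}\,e^{m\int uu's\,d\nu},\\
\E_s\,w_uw_{u'}&=e^{m\int(u+u')s\,d\nu}\,e^{mb_-\int uu'\,d\nu}.
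\end{align*}
Since $s\geq b_-$, Lemma \ref{lem.schur} now applies in the opposite direction.
For all finite sums with coefficients in $H$ and all $s\in\mathcal S$,
\begin{equation}\label{eq.reverse}
\E_s\Big\lVert\sum_jh_jw_{u_j}\Big\rVert^2\leq
\E_s\Big\lVert\sum_jh_j\Pi(u_j)\Big\rVert^2 .
\end{equation}

The span of the $\Pi(u)$ is an algebra of bounded functions. It contains the
constants and generates the $\sigma$-field of the process. It is therefore dense
in $L^4(\P_1)$, where $\P_1$ corresponds to the constant density $1$. Choose
finite sums $\chi_k=\sum_jh_{kj}\Pi(u_{kj})$ with
$\norm{\chi_k-\chi}_{L^4(\P_1)}\leq2^{-k}$, and let
$\phi_k=\sum_jh_{kj}w_{u_{kj}}$. Since
$\int(d\P_s/d\P_1)^2d\P_1=e^{m\int(s-1)^2d\nu}\leq e^{mb_+}$, we have
$\E_s\norm{\chi_k-\chi}^2\leq e^{mb_+/2}4^{-k}$ for all $s\in\mathcal S$.

By \eqref{eq.reverse}, the sequence $\phi_k$ converges almost surely and in
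$L^2$ under each $s\in\mathcal S$. Let $\phi$ be its pointwise limit where it
exists, and $0$ elsewhere. As $\Pi(0)=w_0=1$, inequality \eqref{eq.reverse} also
gives $\E_s\norm{\phi_k-T(s)}^2\leq\E_s\norm{\chi_k-T(s)}^2$. Letting
$k\to\infty$ ends the proof. \qed

\section{Proofs for other losses}

\subsection{Proof of Theorem \ref{thm.discrete}}\label{pf.discrete}

Let $(e_j)$ be the canonical basis of $\ell_2(\mathcal A)$. Apply Theorem
\ref{thm.main} to the map $y\mapsto e_{\phi(y)}$, and call $Z$ the resulting
statistic. Given $Z$, draw $\tphi=j$ with probability proportional to $Z_j^2$.
If $Z=0$, choose $\tphi$ arbitrarily.

Let $K=\card S$, $\delta=\P(\phi(Y)\notin S)$ and
\[
U=K\sum_{j\notin S}Z_j^2,\qquad V=1-\sum_{j\in S}Z_j .
\]
Theorem \ref{thm.main} gives $\E Z_j^2\leq\P(\phi(Y)=j)$, so $\E U\leq K\delta$.
It also shows that $V$ has the same mean as $\un_{\phi(Y)\notin S}$ and no larger
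variance, so $\E V^2\leq\delta$. By the Cauchy--Schwarz inequality,
$K\sum_{j\in S}Z_j^2\geq(1-V)^2$ and
\[
(U+V^2)\big((1-V)^2+U\big)\geq\big(\sqrt U(1-V)+V\sqrt U\big)^2=U .
\]
Therefore, when $U>0$,
\[
\P(\tphi\notin S\,|\,Z)\leq\frac{U}{U+(1-V)^2}\leq U+V^2 .
\]
When $U=0$, either $\tphi\in S$, or $Z=0$ and $V=1$. So the bound $U+V^2$ holds
in all cases, and it remains to take expectations. \qed

\subsection{Proof of Theorem \ref{thm.convex}}\label{pf.convex}

For $f\in L^1(\mu)$, let $I_f(x,z)=\un_{z<f(x)}$. In the Hilbert space
$L^2(\mu\otimes dz)$ we have $\norm{I_f-I_g}^2=\norm{f-g}_1$. Hence
$\Phi=I_\phi-I_0$ is regular. Let $\widehat\Phi$ be given by Theorem
\ref{thm.main}, and let $J=\widehat\Phi+I_0$.

Fix $t$ and $\Omega$, and set $\omega(x,z)=|\Omega'(z-t(x))|$, where $\Omega'$
is the right derivative. Apply \eqref{eq.quad} at the point $I_t-I_0$, with $A$
the multiplication by $\sqrt{\omega\wedge k}$, and let $k\to\infty$. This gives
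\begin{equation}\label{eq.weighted}
\E\iint\omega\,(J-I_t)^2\,dz\,d\mu\leq\E\iint\omega\,|I_{\phi(Y)}-I_t|\,dz\,d\mu
=\E\int\Omega(\phi(Y)-t)\,d\mu .
\end{equation}
Let $\beta(q)=q^2/(q^2+(1-q)^2)\in[0,1]$. The denominator is at least $1/2$, so
\begin{equation}\label{eq.beta}
|\beta(q)-i|\leq2(q-i)^2\qquad\text{for } q\in\R,\ i\in\{0,1\}.
\end{equation}
Define
\[
\tphi(x)=\int_\R\big(\beta(J(x,z))-I_0(x,z)\big)\,dz .
\]
By \eqref{eq.beta}, the integrand is dominated by $2\widehat\Phi^2$, so
$\tphi\in L^1(\mu)$. This statistic depends neither on $t$ nor on $\Omega$.

For almost every $x$ we have $\tphi(x)-t(x)=\Delta_+-\Delta_-$, where
\[
\Delta_+=\int_{z\geq t(x)}\beta(J)\,dz,\qquad
\Delta_-=\int_{z<t(x)}(1-\beta(J))\,dz .
\]
Both integrands lie in $[0,1]$, and $\omega(x,z)$ is nondecreasing as $z$ moves
away from $t(x)$. For a given total mass, the integral against $\omega$ is thus
smallest when the mass fills an interval with an endpoint at $t(x)$. This means
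that
\[
\Omega(\Delta_+)\leq\int_{z\geq t(x)}\omega\,\beta(J)\,dz,\qquad
\Omega(-\Delta_-)\leq\int_{z<t(x)}\omega\,(1-\beta(J))\,dz .
\]
By convexity and \eqref{eq.beta},
\[
\Omega(\tphi(x)-t(x))\leq\Omega(\Delta_+)+\Omega(-\Delta_-)
\leq2\int\omega\,(J-I_t)^2\,dz .
\]
Integrating and using \eqref{eq.weighted} proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm.dev}}\label{pf.dev}

Take for $\mu$ a probability measure carrying an isonormal process
$(W(h))_{h\in H}$ and an independent variable $\varphi$, uniform on $[0,2\pi]$.
Let $g$ denote a standard Gaussian variable.

(i) We have $\norm{W(h)}_p=\norm{g}_p\norm{h}$. Theorem \ref{thm.convex},
applied to $W\circ\phi$, gives a statistic $f$ such that
$\E\norm{f-W(t)}_p^p\leq2\norm{g}_p^p\,\E\norm{\phi(Y)-t}^p$ for all $t$. If
$f\in L^p(\mu)$, let $W(\tphi)$ be the point of the closed subspace $W(H)$
nearest to $f$ in $L^p(\mu)$. Otherwise let $\tphi=0$. In both cases
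$\norm{g}_p\norm{\tphi-t}\leq2\norm{f-W(t)}_p$, and (i) follows.

(ii) We use a bounded trigonometric embedding, as is usual for truncated Hilbert
metrics \cite{MN}. Let $R=1600r$, define $p\geq2$ by $40^p=1/\delta$, and set
\[
E(h)=\cos\Big(\frac{2W(h)}{R\sqrt p}+\varphi\Big).
\]
With $\alpha=\norm{h-h'}/(R\sqrt p)$, the formula for a difference of cosines
gives
\[
\norm{E(h)-E(h')}_p=2\,\norm{\sin\varphi}_p\,\norm{\sin(\alpha g)}_p .
\]
Since $\norm{g}_p\leq\sqrt p$, this is at most $2\min(1,\norm{h-h'}/R)$.

We claim that it is at least $0.15$ when $\norm{h-h'}\geq R$, that is, when
$\alpha\geq1/\sqrt p$. As $\norm{\sin\varphi}_p\geq1/\sqrt2$, it suffices to
show that $\norm{\sin(\alpha g)}_p\geq0.11$. If $\alpha\geq1$, this follows from
$\E\sin^2(\alpha g)=(1-e^{-2\alpha^2})/2$. If $1/\sqrt p\leq\alpha\leq1$, then
$|\sin(\alpha g)|\geq0.84$ on the event $1/\alpha\leq|g|\leq1/\alpha+1$. This
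event has probability at least $\sqrt{2/\pi}\,e^{-(\sqrt p+1)^2/2}\geq e^{-2p}$.
Since $0.84e^{-2}\geq0.11$, the claim is proved.

Apply Theorem \ref{thm.convex} to the bounded map $E\circ\phi$, and call $f$ the
resulting statistic. Choose $\tphi$ in a countable dense subset of $H$ so that
\[
\norm{f-E(\tphi)}_p\leq\inf_{h\in H}\norm{f-E(h)}_p+0.04 .
\]
If $\norm{f-E(t)}_p\leq0.05$, then $\norm{E(\tphi)-E(t)}_p\leq0.14$, and the
claim gives $\norm{\tphi-t}<R$. Hence, by Markov's inequality and the assumption
on $\phi(Y)$,
\[
\P(\norm{\tphi-t}\geq R)\leq2\cdot20^p\,\E\norm{E(\phi(Y))-E(t)}_p^p
\leq2\cdot40^p\big((r/R)^p+\delta^2\big)=4\delta .
\]
This proves (ii). \qed

\section{Proof in the martingale case}\label{pf.mart}

Theorems \ref{thm.discrete}, \ref{thm.convex} and \ref{thm.dev} use the law of
the data only through Theorem \ref{thm.main}. The proof of that theorem uses it
only through \eqref{eq.onW} and the bound $|\theta|\leq\sigma$, which still
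holds. It is therefore enough to check \eqref{eq.onW} under \eqref{CM}.

By conditioning, $\E\Pi_j(a)=(1+\ps{a}{\theta})^j$ and
$\E\Pi_j(a)^2\leq(1+\sigma|a|)^{2j}$. This gives the identity for the means and
justifies the sums over $j$ below. Write $K\preceq K'$ when $K'-K$ is a positive
semidefinite kernel, and let
\[
K_j(a,b)=\E\,\Pi_j(a)\Pi_j(b),\qquad
k(a,b)=1+\ps{a+b}{\theta}+\sigma^2\ps{a}{b}.
\]
With $M_j(a,b)=\E(\ps{a}{X_j}\ps{b}{X_j}|\Fc_{j-1})$, we have
\[
k(a,b)K_{j-1}(a,b)-K_j(a,b)
=\E\Big[\Pi_{j-1}(a)\Pi_{j-1}(b)\big(\sigma^2\ps{a}{b}-M_j(a,b)\big)\Big].
\]
The right side is positive semidefinite by \eqref{CM}, so $K_j\preceq kK_{j-1}$.
For $j=1$ this shows that $k\succeq K_1\succeq0$. By the Schur product theorem,
multiplication by $k$ preserves the order $\preceq$. By induction,
$K_j\preceq k^j$ for all $j$. Averaging over the law of $N$ gives
\[
\E\,\Pi_N(a)\Pi_N(b)\preceq e^{m(k(a,b)-1)}.
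\]
The right side is the Gaussian kernel \eqref{eq.gauss}, so \eqref{eq.onW} holds.
This proves Theorem \ref{thm.mart}. \qed

\section{Tools}

\begin{lemma}\label{lem.schur}
Let $B_1$ and $B_2$ be symmetric bilinear forms on a real vector space, with
$0\leq B_1(a,a)\leq B_2(a,a)$ for all $a$. For all vectors $a_1,\ldots,a_J$ and
real numbers $c_1,\ldots,c_J$,
\[
\sum_{j,k}c_jc_ke^{B_1(a_j,a_k)}\leq\sum_{j,k}c_jc_ke^{B_2(a_j,a_k)} .
\]
\end{lemma}
\begin{proof}
The matrices $K=(B_1(a_j,a_k))$ and $L=((B_2-B_1)(a_j,a_k))$ are positive
semidefinite. With all operations taken entrywise,
\[
e^{K+L}-e^K=\sum_{i\geq0}\sum_{l\geq1}\frac{K^iL^l}{i!\,l!}.
\]
Each term is positive semidefinite by the Schur product theorem.
\end{proof}

We have also used the fact that a Poisson variable with integer mean $n$ has
median $n$, and the Chernoff bounds for a Poisson variable $N$ with mean $m$:
\begin{equation}\label{eq.poisson}
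\P(N\geq x)\leq e^{-\frac{(x-m)^2}{2x}}\quad(x\geq m),\qquad
\P(N\leq x)\leq e^{-\frac{(x-m)^2}{2m}}\quad(0\leq x\leq m).
\end{equation}

\end{document}
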